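\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\bl}{bl}
\DeclareMathOperator{\Flt}{Flt}

\title{Short bases and the covering radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every lattice, in any norm, has a basis whose vectors are no
longer than an absolute constant times the covering radius. This gives a
transference theorem for bases of the optimal order $n$, and shows that the
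flatness constant of the unimodular simplex has the same order as the classical
flatness constant.
\end{abstract}

\section{Introduction}

Let $L$ be a lattice of rank $n$ in $V=\R^n$ and let $K$ be a convex body whose
translates by $L$ cover $V$. The lattice vectors in $K-K$ then generate $L$.
A generating set need not contain a basis, even if it is the set of minimal
vectors \cite{CS}, and the classical conversion of $n$ independent vectors into
a basis may multiply lengths by $n/2$, or by $\sqrt n/2$ for a Euclidean norm
(see \cite{Cassels,MG}). We are concerned with the question whether such a loss
is necessary when lengths are compared with the covering radius.

This loss has left the order of growth of several quantities open.
Let $\bl(L)$ be the least $r$ such that the Euclidean lattice $L$ has a basis of
vectors of length at most $r$, and let $\lambda_1(L^*)$ be the length of a
shortest nonzero dual vector. The product $\bl(L)\lambda_1(L^*)$ occurs in
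Ajtai's work \cite{Ajtai}. The corresponding product is $O(n)$ for independent
vectors, by Banaszczyk \cite{Ban93}, and for generating sets, see Cai
\cite{Cai}. For bases the best published bound that we know of is $O(n^{3/2})$.
Similarly, Averkov, Hofscheier and Nill \cite{AHN} bound the lattice width of a
convex body without a unimodular simplex by $O(n)$ times the flatness constant.
Hunkenschr\"oder, Reuland and Schymura \cite{HRS} find a basis in which all
facet vectors of the Voronoi cell have coordinates at most $n^2$, whereas their
lower bound is linear.

Our main result, Theorem \ref{main}, says that every translate of $CK$ contains
a unimodular simplex, for an absolute constant $C$. No symmetry of $K$ is
needed. As shown in Section \ref{appl}, this closes the first two gaps up to a
constant factor and the third one up to a factor $\log n$. The constant $C$ is
very large and we do not compute it. The covering hypothesis is essential: in
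Section \ref{exam} we construct lattices that are generated by vectors of
length at most $1$ and for which $\bl(L)$ is unbounded.

We first find $n+n^{1-\eps}$ short generators by a random choice and then remove
the superfluous ones in turn, as in Bass's stable range arguments \cite{Bass}.
This requires adding large multiples of one generator to the others. The main
point is that a small part of the family can be arranged into an addition chain
in the manner of Brauer \cite{Brauer}, after which such a multiple is replaced
by a sum of boundedly many generators.

\section{Generating families}\label{gen}

In Sections \ref{gen} to \ref{last} we fix a lattice $L$ of rank $n$, linearly
independent forms $\xi_1,\ldots,\xi_n\in L^*=\mathrm{Hom}(L,\Z)$ and a number
$0<\eps<1$. We assume that $n$ exceeds a bound depending only on $\eps$.
The \emph{height} of $x\in L$ is $\hgt(x):=\max_i|\xi_i(x)|$.
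The index of the sublattice spanned by independent vectors $x_1,\ldots,x_n$
divides $\det(\xi_i(x_j))$. Hence
\begin{equation}\label{index}
[L:\langle x_1,\ldots,x_n\rangle]\le H:=n^{7n}
\qquad\mbox{if all } \hgt(x_j)\le n^6 .
\end{equation}

Families of vectors are indexed, so repetitions are allowed. A family is a
\emph{primitive system} if it is part of a basis of $L$, or equivalently if it
is independent in $L/pL$ for every prime $p$.

\begin{definition}
Let $G$ be a family of $n+k$ vectors generating $L$. We call $k$ its
\emph{excess}. Let $\Z^G$ be the free module with basis $([g])_{g\in G}$.
The kernel $R\cong\Z^k$ of $\Z^G\to L$ is the \emph{relation lattice}.
For $g\in G$ let $\gamma_g\in R^*$ be the coordinate $\rho\mapsto\rho_g$.
A subfamily $X$ \emph{controls} $G$ if the $\gamma_x$, $x\in X$, generate $R^*$.
\end{definition}

The following facts are elementary.

\begin{lemma}\label{gale}
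\begin{enumerate}
\item[(a)] $X$ controls $G$ if and only if $G\setminus X$ is a primitive system.
\item[(b)] If $\gamma_g$ is a primitive element of $R^*$, then $G\setminus\{g\}$
generates $L$. If moreover $X$ controls $G$, then $X\setminus\{g\}$ controls
$G\setminus\{g\}$.
\item[(c)] If the members of $G$ have height at most $n^6$, then $R$ contains
$k$ independent relations with entries of absolute value at most $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $L$ is free, $R/pR$ is the space of relations of $G$ in $L/pL$. Both
conditions say that for no prime $p$ a nonzero element of this space vanishes
on $X$.
(b) Some relation has coefficient $1$ at $g$, so $g$ is superfluous. The new
relation lattice $\ker\gamma_g$ is a direct summand of $R$, so $R^*$ maps onto
its dual.
(c) Express the members of $G$ by $n$ independent ones, using Cramer's rule and
(\ref{index}).
\end{proof}

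\begin{lemma}\label{prim}
Let $G$ be a generating family of excess $k$ and of height at most $n^5$.
Replacing some members by sums of two members, one obtains a generating family
of the same excess that is controlled by at most $k+1+\sqrt{2k\log_2H}$ members.
\end{lemma}

\begin{proof}
We enlarge a primitive system $P\subseteq G$, starting with $P=\emptyset$ and
leaving the members outside $P$ unchanged. Put $j=n-|P|$. The $j+k$ members
outside $P$ generate the lattice $\bar L=L/\langle P\rangle$. Choose among them
$y_1,\ldots,y_j$ independent in $\bar L$, and let $j-c_p$ be their rank in
$\bar L/p\bar L$. Then $c_p\le k$, and $\prod_pp^{c_p}\le H$ by (\ref{index}).
Therefore $\sum_pc_p^2\le k\log_2H$.

At most $c_p^2$ pairs $\{a,b\}$, $a\ne b$, satisfy $y_a+y_b\in p\bar L$. Indeed,
fix a maximal subfamily that is independent modulo $p$. Each such pair involves
one of the $c_p$ remaining vectors, and each of these has at most one partner in
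the subfamily and at most $c_p-1$ partners outside.
So if $\binom j2>k\log_2H$, some $y_a+y_b$ is primitive in $\bar L$. We replace
$y_a$ by this sum and put it into $P$. When the process stops,
$j\le1+\sqrt{2k\log_2H}$, and Lemma \ref{gale}(a) applies.
\end{proof}

\section{Tables}\label{tables}

Let $b\ge2$ and $h\ge1$ be integers and put $r=2h(b-1)$. List the numbers
$\pm jb^i$ ($1\le j<b$, $0\le i<h$) as $\tau_1,\ldots,\tau_r$, beginning with
$1,-1$ and continuing with the pairs $-v,v$ for increasing $v>1$. Each such $v$
is the sum of two earlier terms, possibly equal. So for $l\ge2$ the number
$-\tau_l$ is a sum of one or two earlier terms.

\begin{definition}
A \emph{table} of type $(b,h)$ in $G$ is a subfamily $U=(u_1,\ldots,u_r)$,
together with the linear form $\tau:\Z^U\to\Z$, $[u_l]\mapsto\tau_l$.
Its \emph{head} is $u_1$.
\end{definition}

For $l\ge2$ we obtain an element $w_l\in\ker\tau$ by adding one or two earlier
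basis vectors to $[u_l]$. By expansion in base $b$, for every integer $t$ with
$|t|\le2b^h-2$ there is a sum $m(t)$ of at most $2h$ basis vectors of $\Z^U$
with $\tau(m(t))=t$.

\begin{lemma}\label{move}
Let $U$ be a table in the generating family $G$, let $Z\subseteq G\setminus U$,
and let $t_z$ ($z\in Z$) be integers with $|t_z|\le2b^h-2$. Replace $u_l$ by the
image of $w_l$ for $l\ge2$, and $z\in Z$ by the image of $[z]+m(t_z)$.
The new family generates $L$. Its relation lattice is identified with $R$ in
such a way that $\gamma_g$ is unchanged for $g\notin U$, and the coordinate of
the head becomes
$$\sigma_U-\sum_{z\in Z}t_z\gamma_z,\qquad\mbox{where }
\sigma_U:=\sum_{l=1}^r\tau_l\gamma_{u_l}.$$
\end{lemma}

\begin{proof}
The replacement is a unitriangular change of basis of $\Z^G$. It alters the
basis vectors only by elements of $\Z^U$, so the coordinates outside $U$ are
unchanged. Extend $\tau$ to $\Z^G$ by $[z]\mapsto-t_z$ on $Z$ and by $0$ on the
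remaining members. This form is $1$ on $[u_1]$ and vanishes on all other new
basis vectors, so it is the new coordinate of the head.
\end{proof}

We call this operation a \emph{move}. To choose the $t_z$ we use Iwaniec's bound
for Jacobsthal's function \cite{Iwaniec}: given $\omega\ge2$ primes and one
residue class modulo each, some nonnegative integer of size
$O(\omega^2\log^2\omega)$ lies in none of the classes. In particular:
\begin{itemize}
\item[(J)] One residue class modulo each of at most $n^3+1$ primes can be
avoided by an integer in $[0,n^7]$.
\end{itemize}

\begin{proposition}\label{elim}
Let $G$ be a generating family of height at most $n^5$ that is controlled by at
most $s:=n^{1-\eps}$ members. Then $L$ has a generating family of excess at most
$1$ that contains a primitive system of at least $7n/8$ vectors, and whose
members are sums of at most $C(\eps)$ members of $G$.
\end{proposition}

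\begin{proof}
Let $X$ be the controlling subfamily and $P=G\setminus X$. We take disjoint
tables from $P$, all of type $b=\lceil n^{\eps/2}\rceil$,
$h=\lceil15/\eps\rceil$, and use each of them for one move. Note that
$n^7<b^h\le n^9$. The excess will be lowered by one in each round. Throughout,
$X$ will be a controlling subfamily of at most $s$ unmodified members, disjoint
from the unused part of $P$, and every member will be a sum of at most $1+4h$
original ones. So all heights stay below $n^6$.

We first bound the number of primes that occur. At any stage, evaluate the
elements of $R^*$ on the $k$ relations of Lemma \ref{gale}(c). The forms
$\gamma_g$, and the forms $\sigma_U-\sum t_z\gamma_z$ with $0\le t_z\le n^7$,
take values of size at most $n^{11}H$. So a nonzero minor built from these
values is at most $n!(n^{11}H)^n\le2^{n^3}$ in absolute value and has at most
$n^3$ prime divisors. Hence:
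\begin{itemize}
\item[(M)] Linearly independent forms of this kind stay independent in
$R^*/pR^*$ for all but at most $n^3$ primes $p$.
\end{itemize}
Suppose that the current excess is $k\ge2$. A round has three steps.

\emph{Step 1: a small subfamily $Z\subseteq X$.}
Choose $a,a'\in X$ with $\gamma_a,\gamma_{a'}$ independent. By (M) at most $n^3$
primes divide $\gamma_a$. For every prime $p$, at least $k$ of the $\gamma_x$,
$x\in X$, are nonzero modulo $p$. So for any finite set of primes some
$\gamma_x$ is nonzero modulo at least a fraction $k/s$ of them. A greedy choice
gives $Z\subseteq X$ containing $a,a'$, of size $O((s/k)\log n)$, such that no
prime divides all $\gamma_z$, $z\in Z$.

\emph{Step 2: removing $Z$ from $X$.}
Treat the $z\in Z$ in turn. The group
$R^*/\langle\gamma_x\mid x\in X\setminus\{z\}\rangle$ is cyclic, generated by
$\gamma_z$. If it is infinite, then $\gamma_z$ is primitive. In this case we
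delete $z$ by Lemma \ref{gale}(b) and end the round. Otherwise its order has at
most $n^3$ prime divisors by (M). Take a new table $U$. By (J) there is
$t\in[0,n^7]$ such that $\sigma_U-t\gamma_z$ generates the cyclic group. Perform
the move on $\{z\}$ with this $t$, and replace $z$ in $X$ by the head of $U$.
Then $X$ is still controlling. The modified member $z$ stays in $G$ with the
same $\gamma_z$.

\emph{Step 3: deleting a member.}
Take a new table $U$. Let $\Pi$ consist of the prime divisors of $\gamma_a$ and
one prime $p_0$ modulo which $\gamma_a,\gamma_{a'}$ are independent. For
$p\in\Pi$ put $D_p=\Z\gamma_a+pR^*$. For each $p\in\Pi$ some $\gamma_z$ with
$z\in Z\setminus\{a\}$ lies outside $D_p$.

Starting from $\sigma_U$, subtract $t_z\gamma_z$ for the $z\in Z\setminus\{a\}$
in turn. If $\gamma_z\in D_p$, this does not affect membership in $D_p$.
Otherwise at most one class of $t_z$ modulo $p$ puts the result into $D_p$, and
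we avoid these classes by (J). The final form $\nu$ lies in no $D_p$, $p\in\Pi$.
Thus $\nu$ and $\gamma_a$ have no common prime divisor, and they are independent
because they are so modulo $p_0$.

A prime dividing $\nu-t_a\gamma_a$ makes $\nu$ and $\gamma_a$ dependent, and it
determines the residue of $t_a$. By (M) and (J) we can choose $t_a\in[0,n^7]$
such that $\nu-t_a\gamma_a$ is primitive. After the move on $Z$ with these $t_z$
we delete the head of $U$ by Lemma \ref{gale}(b).

A member of $Z$ is modified at most twice, and once modified it never returns to
$X$. The members of a table other than its head become sums of at most three
vectors and are not changed again. This proves the bound $1+4h$. The number of
tables used in all rounds is $\sum_{k\le s}O((s/k)\log n)=O(s\log^2n)$. They
occupy $O_\eps(n^{1-\eps/2}\log^2n)$ members of $P$. So there are enough tables,
and the unused part of $P$ is a primitive system of at least $7n/8$ vectors.
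\end{proof}

\section{The last relation}\label{last}

If the excess is $1$, then $R^*\cong\Z$, and making a coordinate primitive means
solving a linear equation exactly. To find a solution of polynomial size we need
a table that admits small dual forms. In this section $G$ is a generating family
of $n+1$ vectors of height at most $n^5$ that contains a primitive system $P$
with $|P|\ge7n/8$. The exponents in $n^{O(1)}$ are absolute constants.

\begin{lemma}\label{slots}
There are $\lfloor n^{1/3}\rfloor$ disjoint nonempty subfamilies
$S_l\subseteq P$ of at most $72$ members, with sums $v_l$, and forms
$\theta_l\in L^*$ such that $\theta_l(v_{l'})=\delta_{ll'}$ and
$|\theta_l|\le n^{O(1)}$ on $G$.
\end{lemma}

\begin{proof}
Call $I\subseteq G$ \emph{free} if no nonzero $\eta\in L^*$ with
$|\eta|\le n^{12}$ on $G$ vanishes on $G\setminus I$. The empty family is free.
Siegel's lemma says that $M<N$ homogeneous linear equations in $N$ unknowns,
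with integer coefficients of size at most $A$, have a nonzero integer solution
of size at most $(NA)^{M/(N-M)}$. So if $|G\setminus I|\le n/2$, some nonzero
$\sum a_i\xi_i$ with integers $|a_i|\le n^6$ vanishes on $G\setminus I$, and $I$
is not free.

Let $I$ be a maximal free subfamily and $J=P\setminus I$. Then $|J|\ge n/4$.
By maximality, for each $g\in J$ there is $\eta_g\in L^*$ with
$|\eta_g|\le n^{12}$ on $G$ that vanishes on $J\setminus\{g\}$ and has
$N_g:=\eta_g(g)>0$.

We now pass to a subfamily on which the $N_g$ are well spread, a device familiar
from the sunflower problem \cite{ALWZ}. Put $J_Q=\{g\in J: Q\mid N_g\}$ and let
$Q$ be the largest positive integer with $|J_Q|\ge Q^{-1/24}|J|$. Then
$Q\le n^{12}$, $|J_Q|\ge\sqrt n/4$, and $|J_{Qp}|<p^{-1/24}|J_Q|$ for every
prime $p$. Draw $72$ members of $J_Q$ independently and uniformly. The greatest
common divisor of their $N_g$ differs from $Q$ with probability less than
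$\sum_pp^{-3}<1/4$. They meet a given set of $72n^{1/3}$ members with
probability $o(1)$. So we can choose the disjoint $S_l$ one after the other with
$\gcd(N_g: g\in S_l)=Q$.

Write $Q=\sum_{g\in S_l}a_gN_g$ with integers $|a_g|\le n^{O(1)}$ and put
$\zeta_l=\sum_{g\in S_l}a_g\eta_g$. Then $\zeta_l(v_{l'})=Q\delta_{ll'}$ and
$|\zeta_l|\le n^{O(1)}$ on $G$. The $v_l$ form a primitive system, so for each
$l$ some $\theta\in L^*$ has $\theta(v_{l'})=\delta_{ll'}$. Reduce it modulo
$\langle Q\xi_1,\ldots,Q\xi_n\rangle$ to a form $\theta'$ with
$|\theta'|\le Qn^6$ on $G$. Then $\theta'(v_{l'})\equiv\delta_{ll'}\pmod Q$, and
$$\theta_l:=\theta'-\sum_{l'}\frac{\theta'(v_{l'})-\delta_{ll'}}{Q}\,\zeta_{l'}$$
has the required properties.
\end{proof}

\begin{proposition}\label{exact}
$L$ has a basis whose vectors are sums of at most $C$ members of $G$, where $C$
is an absolute constant.
\end{proposition}

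\begin{proof}
Replace one member of each $S_l$ by $v_l$. This gives a generating family $G'$
with relation lattice $\Z\rho$, where $\rho$ is primitive in $\Z^{G'}$. Put
$b=\lceil n^{1/4}\rceil$ and let $h$ be an absolute constant, to be fixed below.
Then $2r\le\lfloor n^{1/3}\rfloor$ for $r=2h(b-1)$. Let the table $U$ consist of
those $r$ vectors $v_l$ at which $\rho$ has the smallest absolute values. Let
$Z=G'\setminus U$ and let $\rho'$ be the restriction of $\rho$ to $Z$. Then
\begin{equation}\label{small}
\sum_{u\in U}|\rho_u|\le\|\rho'\|_1 .
\end{equation}
We look for a small solution $t\in\Z^Z$ of
\begin{equation}\label{eq}
\sum_{z\in Z}t_z\rho_z=\sigma_U(\rho)-1 .
\end{equation}
As $U$ is a primitive system, $\rho'$ is primitive by Lemma \ref{gale}(a), so
(\ref{eq}) has an integer solution. By (\ref{small}) its right hand side is at
most $(b^h+1)\|\rho'\|_1$ in absolute value. So it also has a real solution
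$t^*$ with all $|t_z^*|\le b^h+1$.

For $u=v_l$ write $\theta_u=\theta_l$. The forms
$\xi_i-\sum_{u\in U}\xi_i(u)\theta_u$ span the annihilator of $U$ in
$L^*\otimes\R$, which has dimension $n-r$. Evaluation on $Z$ maps this
annihilator injectively into the hyperplane of $\R^Z$ orthogonal to $\rho'$,
which has the same dimension. So this hyperplane is spanned by $n$ integer
vectors with entries of size $n^{O(1)}$. Express the difference between $t^*$
and an integer solution by these vectors and round the coefficients. This gives
an integer solution of (\ref{eq}) with
$$|t_z|\le b^h+1+n^A ,$$
where the integer $A$ is an absolute constant, independent of $h$.
With $h=4A+4$ we get $|t_z|\le2b^h-2$.

After the move with these $t_z$, the coordinate of the head takes the value $1$
on $\rho$. Deleting the head leaves $n$ generators of $L$. Each is a sum of at
most $72(1+2h)$ members of $G$.
\end{proof}

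\begin{corollary}\label{core}
If $L$ is generated by at most $n+n^{1-3\eps}$ vectors of height at most $n^4$,
then $L$ has a basis whose vectors are sums of at most $C(\eps)$ of these
generators.
\end{corollary}

\begin{proof}
Lemma \ref{prim} gives a family controlled by at most $n^{1-\eps}$ members.
Apply Proposition \ref{elim} and then, if the excess is not yet $0$,
Proposition \ref{exact}. Both are applied to families of height
$O_\eps(n^4)\le n^5$.
\end{proof}

\section{Carries}\label{carries}

Let $K$ be a convex body with $0\in K$ and $K+L=V$, and let $F\subseteq K$ be a
Borel set of representatives of $V/L$. Choose $u,v\in F$ independently and
uniformly, and let $w\in F$ be the point with $u+v+w\in L$.

\begin{definition}
The random vector $x=u+v+w\in L\cap3K$ is called a \emph{carry}.
\end{definition}

For finite groups, the distribution of carries and its connection with additive
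combinatorics are studied in \cite{DSS}. We need a bound that improves with the
codimension. For a finite set $A\subset\R^n$ let $E(A)$ be the number of
solutions of $a_1+a_2=a_3+a_4$ in $A$. We use two results from
\cite[Sections 2.5 and 5.2]{TV}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) If $E(A)\ge\kappa|A|^3$ with
$0<\kappa\le1/2$, then some $A'\subseteq A$ has $|A'|\ge\kappa^{c}|A|$ and
$|A'+A'|\le\kappa^{-c}|A'|$, where $c$ is an absolute constant.
\item (Freiman) If $A$ has affine dimension $d$, then
$|A+A|\ge(d+1)|A|-\binom{d+1}2$. In particular $d\le2|A+A|/|A|$.
\end{itemize}

\begin{lemma}\label{spread}
There is an absolute constant $0<\alpha\le1/2$ with the following property.
If $p$ is a prime and $pL\subseteq W\subset L$ is a sublattice of index $p^j$,
$j\ge1$, then a carry lies in $W$ with probability at most
$\min(19/20,\,2j^{-\alpha})$.
\end{lemma}

\begin{proof}
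Regard $F$ as a subset of the torus $T=V/W$. The carry lies in $W$ if and only if
$u+v\in-F$ in $T$. Let $\delta$ be the probability of this event.

Suppose that $\delta>19/20$, and normalise volumes by $|F|=1$. Call $u\in F$
good if $|(F+u)\cap(-F)|>3/4$. By Markov's inequality the points that are not
good have volume less than $1/5$. The function $f(y)=|F\cap(F-y)|$ is continuous
on $T$, and $f(u'-u)>1/2$ for good $u,u'$. We have $f(0)=1$, while $f$ vanishes
on the nonzero points of $L/W$. As $T$ is connected, $f(y)=1/2$ for some $y$.
Since $1/2>2/5$, there is $u$ such that $u$ and $u+y$ are both good points of
$F$. Then $f(y)>1/2$, a contradiction.

For the second bound assume $\delta>0$ and put $N=p^j$, $\beta=\delta/2$ and
$\varphi(\xi)=\E\,e^{2\pi i\xi(u)}$ for $\xi\in W^*$. As $F$ is a fundamental
domain for $L$, Parseval's identity gives
\begin{equation}\label{pars}
\sum_{\xi\in\xi_0+L^*}|\varphi(\xi)|^2=1\qquad\mbox{for all }\xi_0\in W^* .
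\end{equation}
With respect to the Haar probability measure on $T$ the density of $u$ is
$N1_F$. Fourier inversion for its triple convolution yields
$\delta N=\sum_{\xi\in W^*}\varphi(\xi)^3$. Let $\Omega$ be the set of
$\xi\in W^*$ with $|\varphi(\xi)|\ge\beta$. By (\ref{pars}), each of the $N$
cosets of $L^*$ contains at most $\beta^{-2}$ elements of $\Omega$, and
$\delta N\le|\Omega|+\beta N$. So $|\Omega|\ge\beta N$.

A large spectrum such as $\Omega$ has large energy (compare \cite{Shkredov}).
Indeed, let $g=\sum_{\xi\in\Omega}c_\xi e^{2\pi i\xi}$, where
$c_\xi=|\varphi(\xi)|/\varphi(\xi)$. Then
$$(\beta|\Omega|)^4\le|\E\,g(u)|^4\le\E\,|g(u)|^4\le N\int_T|g|^4
\le N\,E(\Omega),$$
whence $E(\Omega)\ge\beta^5|\Omega|^3$. By the two results above, some
$\Omega'\subseteq\Omega$ with $|\Omega'|\ge\beta^{5c+1}p^j$ has affine dimension
$d\le2\beta^{-5c}$. This set lies in a coset of a subgroup of $W^*$ of rank $d$.
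So its image in $W^*/L^*\cong\F_p^j$ has at most $p^d$ elements, and
$|\Omega'|\le\beta^{-2}p^d$. It follows that
$$j\le2\beta^{-5c}+(5c+3)\log_2(1/\beta).$$
As $\beta\le1/2$, the right hand side is at most $\beta^{-1/\alpha}$ for a
suitable absolute constant $\alpha$.
\end{proof}

\begin{proposition}\label{few}
Suppose that $n$ is large and that there are independent forms
$\xi_1,\ldots,\xi_n\in L^*$ with $|\xi_i|\le n^4$ on $3K$. Then $L$ is generated
by at most $n+n^{1-\alpha/2}$ vectors of $L\cap3K$.
\end{proposition}

\begin{proof}
Draw independent carries one after the other. Fix a prime $p$ and call a draw
wasted if it does not enlarge the span of the previous ones in $L/pL$. While
this span is a given subspace of codimension $j\ge1$, a draw is wasted with some
probability $q\le\min(19/20,2j^{-\alpha})$. For $\lambda=1.02$ the number $Y_j$
of draws wasted at this level has conditional moment
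$$\E\,\lambda^{Y_j}=\frac{1-q}{1-\lambda q}\le1+q\le\exp(2j^{-\alpha}).$$
So $\E\,\lambda^{Y_1+\cdots+Y_n}\le\exp(4n^{1-\alpha})$. By Markov's inequality
the first $n+\lceil400n^{1-\alpha}\rceil$ draws fail to span $L/pL$ with
probability at most $\exp(-3n^{1-\alpha})$. Hence there is a choice for which
they span $L/pL$ for all primes $p\le e^{\sqrt n}$.

These vectors generate a sublattice of finite index. By (\ref{index}) the index
is at most $H$, and all its prime divisors exceed $e^{\sqrt n}$. So it has at
most $7\sqrt n\log n$ prime factors, counted with multiplicity. By Lemma
\ref{spread} no sublattice of prime index contains $L\cap3K$. Thus at most
$7\sqrt n\log n$ further vectors of $L\cap3K$ are needed to generate $L$.
\end{proof}

\section{Short bases}

A \emph{unimodular simplex} is the convex hull of points $z,z+b_1,\ldots,z+b_n$,
where $z\in L$ and $b_1,\ldots,b_n$ is a basis of $L$. For a Euclidean lattice
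let $\lambda_i$ denote the successive minima and $\mu$ the covering radius.
Banaszczyk's transference theorems \cite{Ban93} state that
\begin{equation}\label{ban}
\lambda_1(L)\lambda_n(L^*)\le n,\qquad \mu(L)\lambda_1(L^*)\le n/2 .
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every lattice $L$ of full rank
in $V=\R^n$ and every convex body $K$ with $K+L=V$, every translate of $CK$
contains a unimodular simplex.
\end{theorem}

\begin{proof}
It suffices to find one translate $y+cK$ containing a unimodular simplex, with
$c$ bounded. For any $y'$ the body $y'-y+K$ contains a lattice point $\ell$, and
then $y'+(c+1)K$ contains $\ell+y+cK$. We find admissible values $c=c_n$ by
induction on $n$, starting with $c_0=0$.

Suppose that $\lambda(K-K)$ contains a nonzero $v\in L$, which we may take to be
primitive. The image of $K$ in $V/\R v$ covers with respect to $L/\Z v$. So the
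image of some $y+c_{n-1}K$ contains a unimodular simplex. Lift its vertices to
$y+c_{n-1}K$ and add vectors from $[0,1)v$ to obtain lattice points
$z_0,\ldots,z_{n-1}$. Together with $z_0+v$ they form a unimodular simplex in
$y+c_{n-1}K+[0,2]v$. This set lies in a translate of $(c_{n-1}+2\lambda)K$.

One can always take $\lambda=1$, because the translates of $K$ by $L$ cover the
connected space $V$ and so cannot be pairwise disjoint. Thus $c_n=2n$ is
admissible, and we use this value up to a large absolute bound $n_0$.

Let $n>n_0$. If $n^{-2}(K-K)$ contains a nonzero lattice vector, then the factor
$c_{n-1}+2n^{-2}$ suffices. Otherwise translate $K$ so that $0\in K$. By John's
theorem there is a Euclidean structure whose unit ball $B$ satisfies
$B\subseteq K-K\subseteq\sqrt n\,B$. Then $\lambda_1(L)\ge n^{-2}$, and
(\ref{ban}) gives independent $\xi_1,\ldots,\xi_n\in L^*$ of length at most
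$n^3$. On $3K$ they are bounded by $3n^{7/2}\le n^4$. By Proposition \ref{few}
and Corollary \ref{core} with $\eps=\alpha/6$, the lattice $L$ has a basis whose
vectors are sums of at most $C(\eps)$ vectors of $3K$. This basis and the origin
lie in $3C(\eps)K$.

Hence we may take $c_n=\max(3C(\eps),\,c_{n-1}+2n^{-2})$ for $n>n_0$. This
sequence is bounded.
\end{proof}

Applying the theorem to a ball whose radius is the covering radius, and taking
differences of vertices, we obtain the following.

\begin{corollary}\label{norm}
For any norm on $\R^n$, every lattice of full rank has a basis whose vectors
have norm at most $2C$ times its covering radius.
\end{corollary}

\begin{remark}
In particular, if $P$ is a parallelohedron centred at the origin, then $2CP$
contains a basis of its lattice. The second Voronoi conjecture (see
\cite{Garber}) asks for a basis among the facet vectors, which lie in $2P$.
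Our method does not prove this conjecture.
\end{remark}

\section{Transference and flatness}\label{appl}

\begin{corollary}\label{transf}
The supremum of $\bl(L)\lambda_1(L^*)$ over all Euclidean lattices of rank $n$
has the exact order $n$.
\end{corollary}

\begin{proof}
Corollary \ref{norm} and (\ref{ban}) give $\bl(L)\lambda_1(L^*)\le Cn$. By the
theorem of Conway and Thompson \cite[Chapter II, \S9]{MH} there are lattices
$L=L^*$ with $\lambda_1(L)^2\ge(1+o(1))\,n/(2\pi e)$, and
$\bl(L)\ge\lambda_1(L)$.
\end{proof}

The \emph{lattice width} of $K$ is the least length of an interval $\xi(K)$ with
$0\ne\xi\in L^*$. The flatness constant $\Flt_n$ is the supremum of the widths of
convex bodies without lattice points. Following \cite{AHN}, let
$\Flt_n(\Delta_n)$ be the supremum of the widths of convex bodies without a
unimodular simplex.

\begin{corollary}
$\Flt_n\le\Flt_n(\Delta_n)\le C\,\Flt_n$. In particular
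$\Flt_n(\Delta_n)=O(n\log^3n)$.
\end{corollary}

\begin{proof}
The first inequality is clear. If $K$ has width greater than $C\Flt_n$, then
every translate of $C^{-1}K$ contains a lattice point. So $C^{-1}K+L=V$, and
Theorem \ref{main} applies. Finally $\Flt_n=O(n\log^3n)$ by Reis and Rothvoss
\cite{RR}.
\end{proof}

A basis of a Euclidean lattice is \emph{$c$-compact} \cite{HRS} if all facet
vectors of the Voronoi cell have coordinates of absolute value at most $c$.
By \cite{HRS} there are lattices for which $c$ has to grow linearly with $n$.

\begin{corollary}
Every Euclidean lattice of rank $n\ge2$ has an $O(n\log n)$-compact basis.
\end{corollary}

\begin{proof}
Let $D$ be twice the Voronoi cell. It contains the facet vectors, and $L$ has
minimum $1$ in the norm with unit ball $D$. For any norm, the product of the
minimum of $L$ and the covering radius of $L^*$ in the dual norm is $O(n\log n)$
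\cite{Ban96}. By Corollary \ref{norm}, $L^*$ has a basis of forms that are
$O(n\log n)$ on $D$. The dual basis of $L$ is as required.
\end{proof}

\section{Examples}\label{exam}

The proof of Theorem \ref{main} used the covering property to obtain few short
generators. We now show that the existence of short generators alone is not
enough. As in the example of Conway and Sloane \cite{CS}, we glue with vectors
of coprime orders. Their supports form an expander, as for the codes in
\cite{SS}.

Let $q\in\{1,2\}$ and let $n$ be large. Put $y=\lfloor(\log n)/100\rfloor$,
$d=y^q$ and $a=\lfloor n/2\rfloor$. Let $\Pi$ be the set of primes in $(y,2y]$
and $N$ their product. By Chebyshev's estimates $N\le4^{2y}\le n^{0.03}$, and
$|\Pi|$ has order $\log n/\log\log n$.

\begin{lemma}\label{expander}
There are sets $A_{p,i}\subseteq\{a+1,\ldots,n\}$ of size at most $d$, for
$p\in\Pi$ and $1\le i\le a$, such that for any $t\le n^{1/4}$ pairs $(p,i)$ at
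least $td/2$ numbers lie in exactly one of the corresponding sets.
\end{lemma}

\begin{proof}
Form each set by $d$ independent uniform draws. For $t$ given pairs, each of the
$td$ draws repeats an earlier one with conditional probability at most
$2td/n\le n^{-1/2}$. So the probability of at least $td/4$ repetitions is at most
$2^{td}n^{-td/8}$. There are at most $n^{2t}$ choices of the pairs, and
$\sum_{t\ge1}(n^22^dn^{-d/8})^t<1$. With fewer than $td/4$ repetitions, at least
$td/2$ numbers are drawn exactly once.
\end{proof}

Let $L_q$ be the lattice generated by the unit vectors $e_1,\ldots,e_n$ and the
vectors
$$g_{p,i}=\frac1p\Big(e_i+\sum_{l\in A_{p,i}}e_l\Big).$$
All these generators have $\ell_q$-norm at most $1$, because $d+1\le p^q$.

\begin{proposition}
There is an absolute constant $c>0$ such that every basis of $L_q$ contains a
vector $x$ with $\|x\|_q^q\ge c\log n/\log\log n$.
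\end{proposition}

\begin{proof}
Every $x\in L_q$ is congruent modulo $\Z^n$ to a sum $\sum c_{p,i}g_{p,i}$ with
$0\le c_{p,i}<p$. For $i\le a$ we have $x_i\equiv\sum_pc_{p,i}/p\pmod\Z$, so the
$c_{p,i}$ are unique. Let $t(x)$ be the number of nonzero $c_{p,i}$. A basis
generates $L_q/\Z^n$, so every pair $(p,i)$ occurs in one of its vectors. Hence
some basis vector $x$ has $t(x)\ge a|\Pi|/n\ge|\Pi|/3$.

We may assume $\|x\|_q^q\le\log n$. If $c_{p,i}\ne0$ for some $p$, then
$|x_i|\ge1/N$. So $t(x)\le|\Pi|N^q\log n\le n^{1/4}$. By Lemma \ref{expander}, at
least $t(x)d/2$ coordinates of $x$ are congruent to a single nonzero
$c_{p,i}/p$, and therefore have absolute value at least $1/(2y)$. Thus
$$\|x\|_q^q\ge\frac{t(x)\,y^q}{2\,(2y)^q}\ge\frac{|\Pi|}{24}.$$
\end{proof}

\begin{corollary}
For all large $n$ there is a Euclidean lattice $L$ of rank $n$, generated by
vectors of length at most $1$, with $\bl(L)\ge\sqrt{c\log n/\log\log n}$.
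So the covering radius in Corollary \ref{norm} cannot be replaced by the length
of a shortest generating set.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{Ajtai} M. Ajtai, Generating hard instances of lattice problems.
Proc. 28th ACM Symposium on Theory of Computing (1996), 99--108.

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu, J. Zhang, Improved bounds for the
sunflower lemma. Ann. of Math. 194 (2021), 795--815.

\bibitem{AHN} G. Averkov, J. Hofscheier, B. Nill, Generalized flatness
constants, spanning lattice polytopes, and the Gromov width.
Manuscripta Math. 170 (2023), 147--165.

\bibitem{Ban93} W. Banaszczyk, New bounds in some transference theorems in the
geometry of numbers. Math. Ann. 296 (1993), 625--635.

\bibitem{Ban96} W. Banaszczyk, Inequalities for convex bodies and polar
reciprocal lattices in $\R^n$ II: Application of $K$-convexity.
Discrete Comput. Geom. 16 (1996), 305--311.

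\bibitem{Bass} H. Bass, $K$-theory and stable algebra.
Publ. Math. IH\'ES 22 (1964), 5--60.

\bibitem{Brauer} A. Brauer, On addition chains.
Bull. Amer. Math. Soc. 45 (1939), 736--739.

\bibitem{Cai} J.-Y. Cai, A new transference theorem in the geometry of numbers
and new bounds for Ajtai's connection factor.
Discrete Appl. Math. 126 (2003), 9--31.

\bibitem{Cassels} J. W. S. Cassels, An Introduction to the Geometry of Numbers.
Springer, 1971.

\bibitem{CS} J. H. Conway, N. J. A. Sloane, A lattice without a basis of minimal
vectors. Mathematika 42 (1995), 175--177.

\bibitem{DSS} P. Diaconis, X. Shao, K. Soundararajan, Carries, group theory, and
additive combinatorics. Amer. Math. Monthly 121 (2014), 674--688.

\bibitem{Garber} A. Garber, The second Voronoi conjecture on parallelohedra for
zonotopes. arXiv:1104.0401.

\bibitem{HRS} C. Hunkenschr\"oder, G. Reuland, M. Schymura, On compact
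representations of Voronoi cells of lattices.
Math. Program. 183 (2020), 337--358.

\bibitem{Iwaniec} H. Iwaniec, On the problem of Jacobsthal.
Demonstratio Math. 11 (1978), 225--231.

\bibitem{MG} D. Micciancio, S. Goldwasser, Complexity of Lattice Problems.
Kluwer, 2002.

\bibitem{MH} J. Milnor, D. Husemoller, Symmetric Bilinear Forms. Springer, 1973.

\bibitem{RR} V. Reis, T. Rothvoss, The subspace flatness conjecture and faster
integer programming. Proc. 64th IEEE Symposium on Foundations of Computer
Science (2023), 974--988.

\bibitem{Shkredov} I. D. Shkredov, On sets of large trigonometric sums.
Izv. Math. 72 (2008), 149--168.

\bibitem{SS} M. Sipser, D. A. Spielman, Expander codes.
IEEE Trans. Inform. Theory 42 (1996), 1710--1722.

\bibitem{TV} T. Tao, V. Vu, Additive Combinatorics.
Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
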